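\documentclass[12pt]{amsart}

\usepackage{amssymb}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\inv}{^{-1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\bar}{\overline}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[A simple group with no exact representations]
{Exel-Pardo algebras and a simple group with no exact representations}
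\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated infinite simple group that has no
nontrivial homomorphism into the unitary group of any exact
$C^*$-algebra. In particular, not every countable group embeds in the
unitary group of the Cuntz algebra $\OO_2$. The example is an explicit
group of unitaries in the Exel-Pardo algebra of a finite automaton.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let a discrete group $G$ act on a finite directed graph $E$, and let
$\varphi$ be a $G$-valued cocycle for this action. From these data Exel
and Pardo \cite{EP} built a $C^*$-algebra $\OO_{G,E}$, generated by a
Cuntz-Krieger family and a unitary representation of $G$. Nekrashevych's
algebras of self-similar groups \cite{Nek09} and Katsura's models for
Kirchberg algebras \cite{Kat08} are special cases. B\'edos, Kaliszewski
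and Quigg \cite{BKQ} extended the construction to topological graphs and
locally compact groups, and observed that the algebra is nuclear when the
action on the vertices is amenable. It can also be nuclear when this
action is not amenable. The construction is thus a rich source of
embeddings of groups into unitary groups of nuclear $C^*$-algebras, and
one may ask whether every countable group has such an embedding, from
this source or from any other. By Kirchberg's embedding theorem \cite{KP}
it makes no difference whether we ask for a nuclear algebra, an exact
algebra, or $\OO_2$. For exact groups the regular representation will do.
For other groups one is free to try all the remaining faithful
representations, and this sometimes succeeds (Remark~\ref{contracting}).

We show that the answer is negative. Theorem~\ref{main} gives a finitely
generated infinite simple group $\Gamma$ such that \emph{every}
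nontrivial unitary representation of $\Gamma$ generates a non-exact
$C^*$-algebra. It follows that there are finitely presented groups that
do not embed in the unitary group of $\OO_2$. It also follows that if
$\Gamma$ acts on a topological graph with compact vertex space and fixes
no vertex, then, whatever the cocycle, the Exel-Pardo algebra has no
nonzero exact quotient. The closest earlier results known to us concern a
single representation: the regular one, for the non-exact groups of
Gromov and Osajda \cite{Gro,Osa}, and the universal one, for the recent
example of a full group $C^*$-algebra that does not embed in the norm
ultrapower of $\OO_2$ \cite{OAI1}. We have not been able to decide
whether $\Gamma$ embeds in the unitary group of that ultrapower.

The proof has two parts. To a self-similar group $G$ we associate a
second self-similar group $L$, whose elements start afresh each time they
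read a new letter $\#$. The group $\Gamma$ is the commutator subgroup of
the R\"over-Nekrashevych group of $L$. By examining the spectrum of an
abelian subgroup, we find $C^*_r(G)$ as a subquotient of the algebra
generated by any faithful representation of the R\"over-Nekrashevych
group. The longer part consists in supplying a non-exact $G$. We use a
group generated by a finite automaton, and no small cancellation theory
is needed. This group is generated by two amenable subgroups. If we
colour the vertices of a deep level of the tree with two colours, and
allow at each vertex only the subgroup of that colour, we get a groupoid
with amenable isotropy. Were $G$ exact, these groupoids would have almost
invariant vectors with supports bounded independently of the level. We
exclude this by a spectral estimate that is passed down the tree one
level at a time. The comparison of local and global almost invariance is
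a familiar way of testing exactness, see \cite{BNSWW}.

Section~\ref{prelims} collects background and a lemma on tensor products.
In Section~\ref{group} we define $G$ and prove that the two subgroups are
amenable. Section~\ref{colour} derives the almost invariant vectors from
exactness, and Section~\ref{gap} shows that they cannot exist. The main
theorem is proved in Section~\ref{simple}. In Section~\ref{conseq} we
draw some consequences, and we also settle, for discrete groups, the
question from \cite[Section~3]{BKQ} of when the reduced correspondence
exists.

\section{Preliminaries}\label{prelims}

Our reference for exactness is \cite{BO}. Nuclear $C^*$-algebras are
exact, and exactness passes to subalgebras, to matrix algebras and, by a
theorem of Kirchberg, to quotients. A countable group $G$ is \emph{exact}
if $C^*_r(G)$ is. In that case $G$ acts amenably on its Stone-\v Cech
compactification \cite{Oza}, so for each finite $S\subset G$ and
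$\epsilon>0$ there are a finite set $D\subset G$ and probability measures
$m_y$ on $D$, for $y\in G$, such that
\begin{equation}\label{A}
\|s\cdot m_y-m_{sy}\|_1\le\epsilon\quad\text{for all }s\in S,\ y\in G.
\end{equation}

Let $X$ be a finite set with at least two elements. A
\emph{self-similar group} over $X$ is a group $G$ of homeomorphisms of
$X^\N$ such that for all $g\in G$ and $x\in X$ there are $gx\in X$ and
$g|_x\in G$ with $g(xz)=(gx)\,g|_x(z)$. By iteration, $G$ acts on the
tree of finite words $v$, and the \emph{sections} $g|_v$ satisfy
$(gh)|_v=g|_{hv}h|_v$. We call $G$ an \emph{automaton group} if it has a
finite generating set that is closed under taking sections. We write
$g^{[v]}$ for the map that sends $vz$ to $vg(z)$ and fixes all points
outside the cylinder $vX^\N$. Each $g\in G$ is uniquely of the form
$(\prod_xg_x^{[x]})\sigma$, where $\sigma$ permutes the first letter and
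the $g_x$ are sections of $g$. In this way $G\subset G\wr\Sym(X)$.

The map $\varphi(g,x)=g|_x$ is a cocycle for the action of $G$ on the
graph with one vertex and edge set $X$. We denote its Exel-Pardo algebra,
in the sense of \cite{EP}, by $\OO_G$. It is universal for Cuntz
isometries $s_x$ and a unitary representation $u$ with
$u_gs_x=s_{gx}u_{g|_x}$.

The \emph{R\"over-Nekrashevych group} $\VV_G$ consists of the
homeomorphisms $v_kz\mapsto w_kg_k(z)$, where $g_k\in G$ and both
$(v_kX^\N)_k$ and $(w_kX^\N)_k$ are finite partitions of $X^\N$. It is
represented in $\OO_G$ by the unitaries $\sum_ks_{w_k}u_{g_k}s_{v_k}^*$.
The elements with all $g_k=1$ form the Higman-Thompson group, which is
finitely generated and has finite abelianization. Together with
$G^{[x]}$, for one letter $x$, it generates $\VV_G$. The commutator
subgroup $\VV_G'$ is infinite and simple, and is contained in every
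nontrivial normal subgroup of $\VV_G$. For these facts see
\cite[Section~9]{Nek04} and \cite[Section~4]{Nek18}.

We close this section with a lemma in the spirit of energy localization
for Schr\"odinger operators. Let $(\KK_v)$ be a finite family of Hilbert
spaces with nonzero closed subspaces $\KK_v^0$. For a bounded
self-adjoint operator $A$ on $\KK_v$, or on $\bigotimes_v\KK_v$, let
$\lambda(A)$ be the infimum of $\la A\xi,\xi\ra$ over the unit vectors of
$\KK_v^0$, or of $\bigotimes_v\KK_v^0$, respectively. Operators on
$\KK_v$ act on the tensor product in the usual way.

\begin{lem}\label{tensor}
Let $A_v$ and $Z_v$ be bounded positive operators on $\KK_v$, and put
$N=\sum_vA_v$. Suppose that $0<\gamma<1$, that $\kappa>0$, and that
\[
0\le T\le(1-\gamma)N\quad\text{and}\quad T\le\kappa\sum_{v\ne w}A_vZ_w.
\]
Then
\[
\lambda(N-T)\ge\min\Bigl\{\frac{\gamma^2}{4\kappa},\
\sum_v\lambda(A_v-Z_v)\Bigr\}.
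\]
\end{lem}

\begin{proof}
The hypotheses survive compression to $\bigotimes_v\KK_v^0$, because in
each product $A_vZ_w$ the two operators act on different factors. So we
may assume that $\KK_v^0=\KK_v$. Put $t=\gamma/(2\kappa)$, and write a
unit vector as $\xi=\xi_0+\xi_1$, where $\xi_0$ is its component in the
spectral subspace $\{N\le t\}$. The positive operator $N-A_w$ commutes
with $A_w$ and $Z_w$. Hence $\xi_0$ lies in $\{N-A_w\le t\}$, and
\[
\la(N-A_w)Z_w\xi_0,\xi_0\ra\le t\la Z_w\xi_0,\xi_0\ra.
\]
Since $T\ge0$, we obtain
\begin{align*}
\la T\xi,\xi\ra
&\le\frac2\gamma\la T\xi_0,\xi_0\ra+\frac1{1-\gamma/2}\la T\xi_1,\xi_1\ra\\
&\le\sum_w\la Z_w\xi_0,\xi_0\ra+(1-\gamma/2)\la N\xi_1,\xi_1\ra.
\end{align*}
Therefore
\[
\la(N-T)\xi,\xi\ra\ge\sum_v\la(A_v-Z_v)\xi_0,\xi_0\ra
+\frac{\gamma t}2\|\xi_1\|^2,
\]
and the lemma follows.
\end{proof}

\section{An automaton group}\label{group}

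Fix an integer $r\ge2$, which will eventually be taken large. Let
$\zeta=e^{\pi i/3}$, let $\mu_6$ be the group generated by $\zeta$, and
put $q=2+\zeta$. Then $|q|^2=7$, and $\{0\}\cup\mu_6$ is a complete set
of residues for $\Z[\zeta]$ modulo $q$. Put
\[
\Lambda=\Lambda_1\oplus\Lambda_2,\qquad
\Lambda_1=\Lambda_2=\Z[\zeta]^r,
\]
and for $n\in\Lambda$ let $|n|$ be the largest modulus of a coordinate.
Our alphabet is
\[
X=\{n\in\Lambda:|n|\le1\},\qquad d=|X|=49^r.
\]
We identify $X$ with $\Lambda/q\Lambda\simeq(\Z/7)^{2r}$ and write
$\oplus,\ominus$ for the group operations on $X$. We identify $X^\N$ with
the $q$-adic completion $\bar\Lambda$ by means of
$(x_k)\mapsto\sum_{k\ge0}q^kx_k$.

For $n\in\Lambda$ let $\tau_n$ be translation by $n$. For $i=1,2$ and
$u\in\mu_6$ let $\rho_i(u)$ multiply the component in $\bar\Lambda_i$ by
$u$. Products of the $\rho_i(u)$ are called \emph{rotations}. The
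translations and rotations generate a virtually abelian self-similar
group $H$.

Choose standard basis vectors $e_1\in\Lambda_2$ and $e_2\in\Lambda_1$;
the crossing of the indices is essential. An \emph{$i$-line} is a coset
in $X$ of the subgroup of order $7$ generated by $e_i$. Let $F_i$ be the
finite abelian group of functions $a\colon X\to\mu_6$ whose product over
each $i$-line is $1$. For $a\in F_i$ define
\begin{align*}
c_{i,a}(x+qz)&=x+q\,\rho_i(a(x))z&&(x\in X,\ z\in\bar\Lambda),\\
b_{i,a}\bigl(q^k(e_i+qz)\bigr)&=q^k\bigl(e_i+q\,c_{i,a}(z)\bigr)
&&(k\ge0,\ z\in\bar\Lambda),
\end{align*}
and let $b_{i,a}$ fix all other points. Thus
\begin{equation}\label{recursion}
b_{i,a}=b_{i,a}^{[0]}\,c_{i,a}^{[e_i]},
\end{equation}
so the $b_{i,a}$ are directed automorphisms of the kind familiar from
Grigorchuk's group. The sets $B_i=\{b_{i,a}\}$ and $C_i=\{c_{i,a}\}$ are
groups isomorphic to $F_i$. The carries produced by adding $e_i$ lie in
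the summand on which $\rho_i$ acts trivially, and so
\begin{equation}\label{shift}
\tau_{e_i}c_{i,a}\tau_{e_i}\inv=c_{i,a(\,\cdot\,\ominus e_i)}.
\end{equation}

\begin{defn}
Let $S$ consist of the $\tau_x$ for $x\in X$, the rotations, and the
elements of $B_1,B_2,C_1,C_2$. Let $G$ be the group generated by $S$, and
for $i=1,2$ put $G_i=\la H,C_1,C_2,B_i\ra$.
\end{defn}

The set $S$ is symmetric and contains $1$. It is closed under sections,
since $x+y=y'+qm$ with $x,y,y'\in X$ forces $|m|\le3/\sqrt7<\sqrt3$ and
hence $m\in X$. So $G$ is an automaton group. It preserves $\Lambda$. It
is generated by elements of finite order, since a translation is a
product of two involutions $z\mapsto n-z$.

The next proof is an elementary instance of the method of germs used in
\cite{JNS}.

\begin{lem}\label{amenable}
The groups $G_1$ and $G_2$ are amenable.
\end{lem}

\begin{proof}
Call a tree automorphism \emph{regular} at a point of $\bar\Lambda$ if it
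agrees with an element of $H$ near that point. An automorphism that is
regular everywhere has all its sections at some level in $H$. Such
automorphisms therefore form a subgroup of an increasing union of
virtually abelian groups, and this subgroup is amenable. The elements of
$S$ are regular everywhere, except that those of $B_1\cup B_2$ need not
be regular at $0$. So each $g\in G$ is regular outside a finite subset of
$\Lambda$.

Let $J$ be the group generated by $B_1$, $B_2$ and the rotations. Its
elements commute with multiplication by $q$, so they are determined by
their restrictions to $\bar\Lambda\setminus q\bar\Lambda$. On this set
their sections at level two are rotations. Hence $J$ is finite. For
$s\in S$ and $n\in\Lambda$ the map $\tau_{s(n)}\inv s\tau_n$ agrees near
$0$ with an element of $J$, and the same follows for all $s\in G$. In
particular, the group of germs of $G$ at any point of $\Lambda$ is
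finite.

By symmetry it is enough to treat $G_1$. Put $K=\la H,C_1,B_1\ra$. Since
$G_1\subset K\wr\Sym(X)$, it suffices to show that $K$ is amenable. Every
$g\in K$ has the form
\[
g(z_1,z_2)=\bigl(g_{z_2}(z_1),\,uz_2+n\bigr),\qquad
u\in\mu_6,\ n\in\Lambda_2,
\]
where each $g_{z_2}$ is a tree automorphism of $\bar\Lambda_1$ that is
everywhere locally of the form $z\mapsto u'z+n'$ with $u'\in\mu_6$ and
$n'\in\Lambda_1$. This need only be checked on generators. For $b_{1,a}$
it holds because $e_1\in\Lambda_2$, so that a fibre
$\bar\Lambda_1\times\{z_2\}$ meets at most one of the cylinders
$q^k(e_1+q\bar\Lambda)$.

Let $N$ be the subgroup of $K$ that preserves every fibre. Then $K/N$ is
virtually abelian, and by the argument of the first paragraph $N$ acts on
each fibre through an amenable group. Let $N_0\subset N$ be finitely
generated. There are finitely many fibres outside which its generators,
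and hence all its elements, are regular. Let $N_1$ be the kernel of the
action of $N_0$ on these fibres, so that $N_0/N_1$ is amenable. If
$N_2\subset N_1$ is finitely generated, its generators are regular
outside a finite subset of $\Lambda$ that $N_2$ fixes pointwise. The
elements of $N_2$ with trivial germs on this finite set form a subgroup
of finite index, and they are regular everywhere. Thus $N_2$ is amenable,
and so in turn are $N_1$, $N_0$, $N$ and $K$.
\end{proof}

\section{Colourings}\label{colour}

Give the space $\Omega=\{1,2\}^\Lambda$ of colourings the uniform product
measure. The group $G$ acts on it by $(g\omega)(n)=\omega(g\inv n)$, and
on
\[
\HH=\ell^2(G)\otimes L^2(\Omega)\quad\text{by}\quad
(U_gf)(h,\omega)=f(g\inv h,g\inv\omega).
\]
Bounded functions on $\Omega$ act on $\HH$ by multiplication. From now on
$D$ denotes a ball $S^l$ in $G$, and $\HH_D=\ell^2(D)\otimes
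L^2(\Omega)$. Note that $D$ is closed under sections.

For $g\in G$ and a finite subgroup $F$ put
\[
\Delta(g)=(1-U_g)^*(1-U_g),\qquad
Q_F=\frac1{2|F|}\sum_{g\in F}\Delta(g).
\]
Then $Q_F$ is the projection onto the orthogonal complement of the
$F$-invariant vectors. We shall often use the inequalities
\begin{gather}
\Delta(g_1\cdots g_k)\le k\sum_l\Delta(g_l),\qquad
\Delta(g)\le4Q_F\quad(g\in F),\label{words}\\
U_gQU_g^*\le(1+\eta)Q+\tfrac2\eta\Delta(g),\label{conj}
\end{gather}
the last of which holds for every projection $Q$ and $0<\eta\le1$. All of
them follow from the triangle inequality.

Let $P_{i,n}$ be the indicator function of $\{\omega:\omega(n)=i\}$. It
commutes with the group $\tau_nB_i\tau_n\inv$, which fixes $n$. Define
projections
\[
Q_{i,n}=P_{i,n}Q_{\tau_nB_i\tau_n\inv}=U_{\tau_n}Q_{i,0}U_{\tau_n}^*,
\qquad
Q'_{i,n}=U_{\tau_n}Q_{C_i}U_{\tau_n}^*.
\]
Thus $Q_{i,n}$ tests invariance under $\tau_nB_i\tau_n\inv$, but only
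when $n$ has colour~$i$.

\begin{prop}\label{almost}
Suppose that $G$ is exact, and let $\epsilon>0$. Then there are $D$ and
$f\in\HH_D$ such that $\sum_g|f(g,\omega)|^2=1$ for almost every
$\omega$, and
\begin{align*}
\|U_sf-f\|^2&\le\epsilon\quad\text{for }s\in S\setminus(B_1\cup B_2),\\
\|P_{i,0}(U_sf-f)\|^2&\le\epsilon\quad\text{for }s\in B_i,\ i=1,2.
\end{align*}
\end{prop}

\begin{proof}
Choose $D$ and $(m_y)$ as in \eqref{A}. For $k\ge1$ let
$\Omega_k\subset\Omega$ be the finite $G$-invariant set of colourings
that are constant on the cosets of $q^k\Lambda$. We regard them also as
functions on $X^k$. For $\omega\in\Omega_k$, call $g\in G$
\emph{$\omega$-admissible} if
\[
g|_v\in G_{\omega(v)}\quad\text{for all }v\in X^k.
\]
If $g$ is $\omega$-admissible and $h$ is $g\omega$-admissible, then $hg$
is $\omega$-admissible and $g\inv$ is $g\omega$-admissible. So
admissibility defines a groupoid with unit space $\Omega_k$. Its isotropy
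group $K_\omega$ at $\omega$ has a subgroup of finite index that embeds
in $\prod_vG_{\omega(v)}$, and is amenable by Lemma~\ref{amenable}.

In each orbit choose a point $\omega_0$ and a left invariant mean $M$ on
$K_{\omega_0}$. If $\omega=y\omega_0$ with $y$ being
$\omega_0$-admissible, put
\[
\eta_\omega(g)=M\bigl(h\mapsto m_{yh}(g)\bigr).
\]
This is a probability measure on $D$. It does not depend on $y$, which is
unique up to right multiplication by $K_{\omega_0}$. Consequently
\begin{equation}\label{eta}
\|s\cdot\eta_\omega-\eta_{s\omega}\|_1\le\epsilon
\quad\text{whenever $s\in S$ is $\omega$-admissible.}
\end{equation}
Put $O_s=\Omega$ for $s\in S\setminus(B_1\cup B_2)$, and
$O_s=\{\omega:\omega(0)=i\}$ for $s\in B_i\setminus\{1\}$. This is an
$s$-invariant clopen set, and $s$ is $\omega$-admissible for all
$\omega\in O_s\cap\Omega_k$. Indeed, the only sections of generators that
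can lie outside $G_1\cap G_2$ are those of elements of $B_i$ at the word
$0^k$, and these lie in $B_i$.

For $g\in G$ consider the measure
$\mu_{k,g}=|\Omega_k|\inv\sum_{\omega\in\Omega_k}\eta_\omega(g)\delta_\omega$
on $\Omega$. Along a subsequence, each $\mu_{k,g}$ converges weak$^*$ to
a measure $\mu_g$, which vanishes for $g\notin D$. A finite subset of
$\Lambda$ injects into $\Lambda/q^k\Lambda$ for large $k$, so
$\sum_g\mu_g$ is the product measure. Let $f(g,\cdot)$ be the square root
of the density of $\mu_g$. By \eqref{eta} and lower semicontinuity of the
total variation norm,
\[
\sum_g\bigl\|(s_*\mu_{s\inv g}-\mu_g)|_{O_s}\bigr\|\le\epsilon.
\]
Since $|\sqrt a-\sqrt b|^2\le|a-b|$, the function $f$ is as required.
\end{proof}

\section{A spectral gap}\label{gap}

In this section $K,K',\dots$ denote positive constants that are bounded
by a fixed polynomial in $r$ and do not depend on any other parameter. We
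write $A\lesssim B$ for $A\le KB$. These constants will be played off
against $d=49^r$.

Put $W=G\wr\Sym(X)$. This group also preserves $\Lambda$, and the
formulas of Section~\ref{colour} define operators on
$\widetilde\HH=\ell^2(W)\otimes L^2(\Omega)$ that extend those on $\HH$.
Write elements of $W$ as $(\prod_xg_x^{[x]})\sigma$, and identify
$\omega\in\Omega$ with the family of colourings $m\mapsto\omega(x+qm)$.
Then $\widetilde\HH$ becomes a direct sum, indexed by $\sigma$, of copies
of $\HH^{\otimes X}$. If $A^{[x]}$ denotes the operator $A$ acting on the
factor $x$ in each copy, then
\[
U_{g^{[x]}}=U_g^{[x]},\qquad P_{i,x+qm}=P_{i,m}^{[x]},\qquad
\HH_D\subset\bigoplus_\sigma\HH_D^{\otimes X}.
\]
We use the notation $\lambda_D$ for the quantity $\lambda$ of
Lemma~\ref{tensor}, relative to $\HH_D$ and its tensor powers.

Let $\beta_1,\dots,\beta_{4r}$ be the $\Z$-basis of $\Lambda$ that
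consists of the standard basis vectors and their multiples by $\zeta$.
For $j\ge1$ and a character $\chi$ of $\Lambda$ put
\[
\psi_j(\chi)=\min\Bigl\{1,\ 7^{2j}\max_k|\arg\chi(\beta_k)|^2\Bigr\},
\]
with arguments in $[-\pi,\pi]$. Applying $\psi_j$ to the representation
$n\mapsto U_{\tau_n}$ gives a positive contraction $R_j$, which measures
the failure of invariance under translations of size about $7^j$.
Expanding $n$ in the basis, we see that
\begin{equation}\label{R}
\Delta(\tau_n)\lesssim R_j\quad\text{for }|n|\le7^{j+2}.
\end{equation}
On the other hand, let $N_j=\{l\beta_k:1\le l\le7^j,\ 1\le k\le4r\}$.
Then
\begin{equation}\label{average}
\frac14\max_{n\in N_j}|\chi(n)-1|^2\le\psi_j(\chi)
\lesssim\frac1{|N_j|}\sum_{n\in N_j}|\chi(n)-1|^2.
\end{equation}
To see the second inequality, let $\theta$ be the argument at which the
maximum defining $\psi_j$ is attained. If $7^j|\theta|\le2\pi$, use
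$|e^{il\theta}-1|\ge2l|\theta|/\pi$ for $l\le7^j/2$. Otherwise the
average of $e^{il\theta}$ over $1\le l\le7^j$ has modulus at most $1/2$.

Finally, put
\[
Z_j=Q_{C_1}+Q_{C_2}+R_j.
\]
The first of three estimates says that $Z_j$ controls independent
translations in all $d$ factors at once, with a constant much smaller
than~$d$.

\begin{lem}\label{independent}
We have $1-\prod_{x\in X}\bigl(1-R_{j+1}^{[x]}\bigr)\lesssim Z_j$.
\end{lem}

\begin{proof}
Fix $n\in N_{j+1}$, say $n\in\Lambda_i$. For $w\colon X\to\Lambda_i$ put
$t_w=\prod_x\tau_{w(x)}^{[x]}$. If $w$ is the constant $m$ then
$t_w=\tau_{qm}$, and in general
\[
[c_{i,a},t_w]=c_{i,a}t_wc_{i,a}\inv t_w\inv=t_{(a-1)w}.
\]
Suppose that $I\subset X$ meets each $i$-line at most once. Let $a$ and
$a'$ both equal $\zeta$ on $I$, let them equal $\zeta\inv$ on
$I\oplus e_i$ and on $I\oplus e_i\oplus e_i$ respectively, and let them
equal $1$ elsewhere. Then $a,a'\in F_i$, and
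$(a-1)(a'-1)=(\zeta-1)^21_I=\zeta^41_I$. Hence
\[
t_{n1_I}=\bigl[c_{i,a'},[c_{i,a},\tau_{q\zeta^2n}]\bigr].
\]
Every subset of $X$ is a disjoint union of seven such sets, so
\eqref{words} and \eqref{R} give
\begin{equation}\label{subset}
\Delta(t_{n1_I})\lesssim Z_j\quad\text{for all }I\subset X,\ n\in N_{j+1}.
\end{equation}

The operators on the left of \eqref{subset}, and the $R_{j+1}^{[x]}$, are
continuous functions of a representation of $\Lambda^X$. We compare them
at a character $(\chi_x)$. Put
\[
s_n=\sum_x|\chi_x(n)-1|^2,\qquad\Psi=\sum_x\psi_{j+1}(\chi_x),
\]
and assume, as we may, that $\Psi>0$. The average of $\Delta(t_{n1_I})$
over all $I\subset X$ is
\[
2-2\operatorname{Re}\prod_x\frac{1+\chi_x(n)}2
\ge2-2e^{-s_n/8}\ge\frac15\min\{1,s_n\}
\ge\frac{s_n}{20\Psi}\min\{1,\Psi\},
\]
where the last step uses $s_n\le4\Psi$. By \eqref{average}, the average
of $s_n$ over $n\in N_{j+1}$ is at least $\Psi/K$. Since
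$\min\{1,\Psi\}\ge1-\prod_x(1-\psi_{j+1}(\chi_x))$, averaging
\eqref{subset} over $I$ and $n$ proves the lemma.
\end{proof}

The second estimate extracts both factors of \eqref{recursion}. It will
be important that the first term on the right has coefficient exactly
$1$.

\begin{lem}\label{feed}
Let $n=x+qm$ and $n+e_i=y+qm'$, where $x,y\in X$ and $m,m'\in\Lambda$.
Then $Q_{i,n}$ acts only on the factors $x$ and $y=x\oplus e_i$, and
\[
Q_{i,n}+\Delta(\tau_{e_i})^{[y]}\ge
Q_{i,m}^{[x]}\bigl(1-Q_{i,m'}'^{\,[y]}\bigr)
+\tfrac1{16}P_{i,m}^{[x]}Q_{i,m'}'^{\,[y]}.
\]
\end{lem}

\begin{proof}
By \eqref{recursion}, the group $F=\tau_nB_i\tau_n\inv$ consists of the
elements
\[
g_a=(\tau_mb_{i,a}\tau_m\inv)^{[x]}(\tau_{m'}c_{i,a}\tau_{m'}\inv)^{[y]},
\qquad a\in F_i.
\]
This gives the first assertion. The projections $P=P_{i,m}^{[x]}$ and
$Q'=Q_{i,m'}'^{\,[y]}$ commute with all the operators in the inequality,
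by \eqref{shift}, so we can argue on their joint eigenspaces. Where $P=0$
the right-hand side vanishes. Where $P=1$ and $Q'=0$, the second factor
of $g_a$ acts trivially, so that $Q_{i,n}=Q_{i,m}^{[x]}$.

It remains to treat $P=Q'=1$, where $Q_{i,n}=Q_F$. Put
$t=\tau_{e_i}^{[y]}$. By \eqref{shift},
\[
[g_a,t]=(\tau_{m'}c_{i,\tilde a}\tau_{m'}\inv)^{[y]},\qquad
\tilde a=a/a(\,\cdot\,\ominus e_i).
\]
If $\tilde a=1$ then $a$ is constant on each $i$-line, with a value
$u\in\mu_6$ such that $u^7=1$, so $a=1$. Thus $a\mapsto\tilde a$ is a
bijection of $F_i$. By \eqref{words} we have
$\Delta([g_a,t])\le32Q_F+8\Delta(t)$, and averaging over $a$ gives
$Q'\le16Q_F+4\Delta(t)$, as required.
\end{proof}

Next we average over the position $n$. For a finitely supported
probability measure $\nu$ on $\Lambda$ put
\[
Q(\nu)=\sum_{i=1,2}\sum_n\nu(n)Q_{i,n}.
\]
Let $\upsilon_l$ be the uniform measure on the $d^l$ points
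$x_0+qx_1+\dots+q^{l-1}x_{l-1}$ with $x_k\in X$. These points satisfy
$|n|\le7^{l/2}$. For $j\ge30$ put
\[
\nu_j=\frac1j\sum_{l=j+1}^{2j}\upsilon_l,\qquad
\nu_j'=\frac1j\sum_{l=j}^{2j-1}\upsilon_l.
\]
Then $\nu_j(x+qm)=\nu_j'(m)/d$. The third estimate says that passing from
$\nu_j'$ to $\nu_{j+1}$ incurs only a summable loss.

\begin{lem}\label{spread}
We have $Q(\nu_{j+1})\le(1+18/j^2)\,Q(\nu_j')+KR_{j+1}$.
\end{lem}

\begin{proof}
If $\alpha$ and $\alpha'$ are probability measures on
$\{|n|\le7^{j+1}\}$, then \eqref{conj} and \eqref{R} give
\[
Q(\alpha')\le(1+\eta)Q(\alpha)+\frac{K'}\eta R_{j+1}
\quad\text{for }0<\eta\le1.
\]
Cancelling the common part of the two measures, we can write
$\nu_{j+1}-\nu_j'=\theta(\alpha'-\alpha)$ with $\theta=3/(j+1)$ and
$\alpha,\alpha'$ as above. Using the displayed inequality first with
$\eta=\theta$ and then with $\eta=1$, we get
\[
Q(\nu_{j+1})-Q(\nu_j')\le\theta^2Q(\alpha)+K'R_{j+1}
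\le2\theta^2Q(\nu_j')+2K'R_{j+1}.
\qedhere
\]
\end{proof}

For $j\ge30$ put $w_j=\frac12\prod_{k\ge j}(1+18/k^2)$, so that
$\frac12\le w_j\le1$, and define
\[
E_j=w_jQ(\nu_j)+\tfrac1{512}Z_j.
\]
Colourings in which one colour is scarce have to be penalized. Let $p_j$
be the indicator function of the set where
$\sum_m\nu_j'(m)P_{i,m}<\frac14$ for $i=1$ or $i=2$. Since
$\nu_j'(m)\le d^{-j}$ for all $m$, Chebyshev's inequality gives
\begin{equation}\label{chebyshev}
\int_\Omega p_j\le4d^{-j}.
\end{equation}
For a bounded function $h$ on $\Omega$ put $\bar h=d\inv\sum_xh^{[x]}$.
This is again a function on $\Omega$, with the same integral as $h$.

\begin{prop}\label{descent}
If $r$ is sufficiently large, there is $c>0$ such that
\[
\lambda_D\bigl(E_j+\bar{h+p_j}\bigr)\ge
\min\bigl\{c,\ \lambda_D(E_{j+1}+h)\bigr\}
\]
for all $D$, all $j\ge30$, and all bounded measurable $h\ge0$ on
$\Omega$.
\end{prop}

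\begin{proof}
Write $R=R_{j+1}$, $Z=Z_{j+1}$ and $\nu'=\nu_j'$. We apply
Lemma~\ref{tensor} twice.

First divide $X$ into \emph{blocks} $I$, the $d/49$ cosets of the
subgroup generated by $e_1$ and $e_2$. By Lemma~\ref{feed}, the positive
operators
\begin{align*}
O_I&=\sum_{x\in I}\Bigl(w_j\sum_{i,m}\nu'(m)Q_{i,x+qm}+(h+p_j)^{[x]}\Bigr),\\
R_I&=1-\prod_{x\in I}\bigl(1-R^{[x]}\bigr)
\end{align*}
act on $\HH^{\otimes I}$. By Lemma~\ref{independent} there is $\alpha>0$,
with $1/\alpha$ bounded by a polynomial in $r$, such that
\[
E_j+\bar{h+p_j}\ge\frac1d\sum_IO_I+2\alpha\Bigl(1-\prod_I(1-R_I)\Bigr)
=\sum_IA_I-T
\]
on $\widetilde\HH$, where
\[
A_I=\frac1dO_I+2\alpha R_I,\qquad
T=2\alpha\Bigl(\sum_IR_I-1+\prod_I(1-R_I)\Bigr).
\]
The $R_I$ are commuting positive contractions, so
\[
0\le T\le\Bigl(1-\frac{49}d\Bigr)\sum_IA_I,\qquad
T\le\alpha\sum_{I\ne I'}R_IR_{I'}\le\frac12\sum_{I\ne I'}A_IR_{I'}.
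\]
We may therefore use Lemma~\ref{tensor} with $\alpha R_I$ in the role of
$Z_v$. Since $R_I\ge\frac1{49}\sum_{x\in I}R^{[x]}$, it gives
\begin{equation}\label{blocks}
\lambda_D\bigl(E_j+\bar{h+p_j}\bigr)\ge
\min\Bigl\{c_1,\ \frac1d\sum_I\lambda_D\Bigl(O_I+M\sum_{x\in I}R^{[x]}\Bigr)\Bigr\},
\end{equation}
where $M=\alpha d/49$ and $c_1>0$ depends only on $r$. Observe that $M$
exceeds any given polynomial in $r$ once $r$ is large.

Now fix a block $I$. For $x\in I$, $i=1,2$ and $m$ in the support of
$\nu'$, let $y$ and $m'$ be as in Lemma~\ref{feed}. Then
$|m'|\le7^j+2$, so \eqref{conj} and \eqref{R} yield
\begin{equation}\label{compare}
\tfrac12Q_{C_i}-K'R\le Q'_{i,m'}\le K'Z.
\end{equation}
Since $\sum_m\nu'(m)P_{i,m}\ge\frac14(1-p_j)$, it follows that
\[
\sum_m\nu'(m)P_{i,m}^{[x]}Q_{i,m'}'^{\,[y]}\ge
\tfrac18\bigl(Q_{C_i}^{[y]}-p_j^{[x]}\bigr)-K'R^{[y]}.
\]
Add up the inequalities of Lemma~\ref{feed} with weights $w_j\nu'(m)$,
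and use $\Delta(\tau_{e_i})\lesssim R$. For each $i$, the letter $y$ runs
through $I$ when $x$ does. The negative multiples of $p_j^{[x]}$ are
absorbed by the terms $p_j^{[x]}$ of $O_I$. We find that
\[
O_I+M\sum_{x\in I}R^{[x]}\ge\sum_{x\in I}A^{[x]}-T',
\]
where
\begin{align*}
A&=w_jQ(\nu')+h+\tfrac1{256}Z+(M-K'')R,\\
T'&=w_j\sum_{x\in I}\sum_{i,m}\nu'(m)\,Q_{i,m}^{[x]}Q_{i,m'}'^{\,[y]}.
\end{align*}
Take $r$ so large that $M\ge K''+K$, with $K$ as in Lemma~\ref{spread}.
Clearly $0\le T'\le\sum_xw_jQ(\nu')^{[x]}$. By \eqref{compare} we also
have
\[
T'\le2K'\sum_{y\in I}Z^{[y]}\quad\text{and}\quad
T'\le K'\sum_{x\ne y}A^{[x]}Z^{[y]}.
\]
The first two of these upper bounds show that
$(1+\frac1{512K'})T'\le\sum_xA^{[x]}$. So Lemma~\ref{tensor} applies with
$\frac1{512}Z$ in the role of $Z_v$. By Lemma~\ref{spread},
$A-\frac1{512}Z\ge E_{j+1}+h$. Hence
\[
\lambda_D\Bigl(O_I+M\sum_{x\in I}R^{[x]}\Bigr)\ge
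\min\bigl\{c_2,\ 49\,\lambda_D(E_{j+1}+h)\bigr\},
\]
where $c_2>0$ depends only on $r$. Substituting in \eqref{blocks} proves
the proposition with $c=\min\{c_1,c_2/49\}$.
\end{proof}

\begin{cor}\label{nonexact}
If $r$ is sufficiently large, then $G$ is not exact.
\end{cor}

\begin{proof}
Put $c_0=\min\{c,1/2048\}$, and fix $j_0\ge30$ with
$\sum_{j\ge j_0}4d^{-j}<c_0/2$. By \eqref{words}, \eqref{conj} and
\eqref{average}, the operator $E_{j_0}$ is dominated by a multiple of
\[
\sum_{s\in S\setminus(B_1\cup B_2)}\Delta(s)
+\sum_{i=1,2}\sum_{s\in B_i}P_{i,0}\Delta(s).
\]
Suppose that $G$ is exact. Proposition~\ref{almost} then provides $D$ and
$f\in\HH_D$ with $\sum_g|f(g,\cdot)|^2=1$ and
$\la E_{j_0}f,f\ra<c_0/2$.

Choose $k>j_0$ with $7^k\ge2|D|^2$. At least half of the $n\in N_k$
satisfy $\tau_n\notin DD\inv$, and for these the compression of
$\Delta(\tau_n)$ to $\HH_D$ is $2$. So $\lambda_D(R_k)\ge\frac14$ by
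\eqref{average}, and $\lambda_D(E_k)\ge c_0$. Define $h_k=0$ and
$h_j=\bar{h_{j+1}+p_j}$ for $j_0\le j<k$. Proposition~\ref{descent} and
downward induction give $\lambda_D(E_{j_0}+h_{j_0})\ge c_0$. However,
\[
\la h_{j_0}f,f\ra=\int_\Omega h_{j_0}<c_0/2
\]
by \eqref{chebyshev}, so $\la(E_{j_0}+h_{j_0})f,f\ra<c_0$. This is a
contradiction.
\end{proof}

\section{The simple group}\label{simple}

For the moment let $G$ be any countable self-similar group over an
alphabet $X$ whose size $d$ is not divisible by $3$. Adjoin a letter to
get $X'=X\cup\{\#\}$. A sequence in $X'^{\,\N}$ has the form
$w_0\#w_1\#w_2\cdots$, where the $w_k$ are possibly empty words over $X$,
and the last one, if there is a last one, is infinite. Let $L=G\times G$
act by
\[
(h,g)(w_0\#w_1\#w_2\cdots)=h(w_0)\#g(w_1)\#g(w_2)\cdots.
\]
This action is faithful and self-similar, with
\[
(h,g)|_x=(h|_x,g)\quad(x\in X),\qquad(h,g)|_\#=(g,g).
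\]
If $G$ is an automaton group, then so is $L$.

We identify $G$ with the subgroup $1\times G$ of $\VV_L$. It fixes the
point $z'=\#\#\#\cdots$. If $w_1,w_2,\dots$ is a list of all finite words
over $X$, then the point $z=\#w_1\#w_2\cdots$ has trivial stabilizer in
$G$.

\begin{thm}\label{subquotient}
Let $\pi$ be a unitary representation of $\VV_L$ that is nontrivial on
$\VV_L'$. Then $C^*_r(G)$ is a quotient of a $C^*$-subalgebra of
$C^*(\pi(\VV_L))$.
\end{thm}

\begin{proof}
The kernel of $\pi$ does not contain $\VV_L'$, so $\pi$ is faithful.
Choose three distinct letters $y_k\in X'$, indexed by $k\in\Z/3$. For $f$
in the abelian group $A=C(X'^{\,\N},\Z/3)$ and $v\in\VV_L$, define
elements of $\VV_L$ by
\[
a_f(y_k\xi)=y_{k+f(\xi)}\xi,\qquad\iota(v)(y_k\xi)=y_k\,v(\xi),
\]
letting both fix the sequences that start with another letter. The maps
$a$ and $\iota$ are injective homomorphisms, and
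\begin{equation}\label{covariant}
\iota(v)a_f\iota(v)\inv=a_{f\circ v\inv}.
\end{equation}
The dual of $A$ is the compact group of finitely additive $\Z/3$-valued
measures on the clopen subsets of $X'^{\,\N}$. Let $\Sigma$ be the support
of the spectral measure of $f\mapsto\pi(a_f)$. This set is closed, it is
$\VV_L$-invariant by \eqref{covariant}, and it contains some $\mu\ne0$
because $\pi$ is faithful. We claim that
\begin{equation}\label{atoms}
\alpha\delta_z+\beta\delta_{z'}\in\Sigma
\quad\text{for some $\alpha,\beta\in\Z/3$ with $\alpha\ne0$.}
\end{equation}

Choose a proper cylinder $P$ with $\mu(P)\ne0$, and a positive multiple
$m$ of $3$ with $m\equiv1\pmod d$. Among any $3m$ disjoint cylinders
there are $m$ with the same measure, and their union has measure zero.
Let $n$ be so large that $z$ and $z'$ lie in different cylinders of
length $n$. Subdividing the complement of $P$ finely enough, we obtain a
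partition of $X'^{\,\N}$ consisting of $P$, of $(d+1)^n-2$ sets of
measure zero that are each a union of $m$ cylinders, and of a nonempty
remainder $P'$, which is a union of $m'$ cylinders. The size of any
partition into cylinders is $1$ modulo $d$, and this forces
$m'\equiv1\pmod d$. Conversely, a cylinder can be subdivided into any
number of cylinders that is $1$ modulo $d$. So there is an element $v_n$
of the Higman-Thompson group that maps the members of our partition onto
the cylinders of length $n$, taking $P$ to the one containing $z$ and
$P'$ to the one containing $z'$. On unions of cylinders of length $n$,
the measure $(v_n)_*\mu\in\Sigma$ agrees with
$\alpha\delta_z+\beta\delta_{z'}$, where $\alpha=\mu(P)$ and
$\beta=\mu(X'^{\,\N})-\alpha$. Letting $n\to\infty$ proves \eqref{atoms}.

The measure in \eqref{atoms} has trivial stabilizer in $G$. Given a
finite set $F\subset G\setminus\{1\}$, it therefore has an open
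neighbourhood $O$ with $gO\cap O=\varnothing$ for all $g\in F$. The
spectral subspace of $O$ is nonzero, and by \eqref{covariant} a unit
vector $\eta$ in it satisfies
\[
\la\pi(\iota(g))\eta,\eta\ra=0\quad\text{for }g\in F.
\]
Taking a limit of such vector states, we get a state on
$C^*(\pi(\iota(G)))$ that vanishes on $\pi(\iota(g))$ for all $g\ne1$.
Its GNS representation maps this algebra onto $C^*_r(G)$.
\end{proof}

We return to the group $G$ of Section~\ref{group}, with $r$ as in
Corollary~\ref{nonexact}. Its alphabet has $49^r$ letters, so the above
applies. Put $\Gamma=\VV_L'$.

\begin{thm}\label{main}
The group $\Gamma$ is finitely generated, infinite and simple. Every
homomorphism from $\Gamma$ into the unitary group of a unital exact
$C^*$-algebra is trivial.
\end{thm}

\begin{proof}
The group $L=G\times G$ is generated by finitely many elements of finite
order. By the facts recalled in Section~\ref{prelims}, $\VV_L$ is then
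finitely generated with finite abelianization. So the infinite simple
group $\Gamma$ has finite index $k$ in $\VV_L$ and is finitely generated.

Suppose that $\Gamma$ has a nontrivial homomorphism into the unitary
group of an exact algebra $B$. Inducing it, we get a unitary
representation of $\VV_L$ in the exact algebra $M_k(B)$ that is
nontrivial on $\Gamma$. By Theorem~\ref{subquotient}, $C^*_r(G)$ is
exact. This contradicts Corollary~\ref{nonexact}.
\end{proof}

\section{Consequences and remarks}\label{conseq}

\subsection{}
We begin with finitely presented examples.

\begin{cor}
There is a finitely presented group that does not embed in the unitary
group of $\OO_2$, or of any other unital exact $C^*$-algebra.
\end{cor}

\begin{proof}
Automaton groups have solvable word problem, and elements of $\VV_L$ can
be multiplied and tested for triviality by refining their tables. So
$\Gamma$ has solvable word problem, and it embeds in a finitely presented
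group by Higman's theorem \cite{Hig}.
\end{proof}

\begin{rem}
According to the preprint \cite{OAI2}, every finitely generated group
with solvable word problem embeds in a finitely presented simple group.
Applied to $\Gamma$, this gives a finitely presented simple group for
which the conclusion of Theorem~\ref{main} holds.
\end{rem}

\subsection{}
For an action of $\Gamma$ on a topological graph $E$ with a cocycle
$\varphi$, let $Y^\varphi$ be the correspondence over
$C_0(E^0)\rtimes\Gamma$ defined in \cite[Section~3]{BKQ}, and let
$\TT_{Y^\varphi}$ and $\OO_{Y^\varphi}$ be its Toeplitz and Cuntz-Pimsner
algebras.

\begin{cor}
If $E^0$ is compact and $\Gamma$ fixes no vertex, then no nonzero
quotient of $\TT_{Y^\varphi}$ or of $\OO_{Y^\varphi}$ is exact.
\end{cor}

\begin{proof}
Since $Y^\varphi$ is nondegenerate, a nonzero quotient receives a unital
homomorphism from $C(E^0)\rtimes\Gamma$. If the quotient is exact, then
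$\Gamma$ is sent to $1$. The spectrum of the image of $C(E^0)$ is then a
nonempty set of fixed vertices.
\end{proof}

\begin{rem}\label{contracting}
The passage from $G$ to $L$ cannot be omitted. By the proof of
Lemma~\ref{amenable}, near each point an element of $G$ either agrees
with an element of $H$ or has the form $\tau_{n'}g\tau_n\inv$ with
$g\in J$, the point being $n\in\Lambda$. Taking a section replaces
$\tau_n$ by some $\tau_m$ with $|m|\le(|n|+2)/\sqrt7$, and elements of
$\Lambda$ have finite expansions in base $q$. Hence the sufficiently deep
sections of any element of $G$ lie in one finite set, that is, $G$ is
contracting. The algebra $\OO_G$ is therefore nuclear, see
\cite{Nek09,GNSV}, and the non-exact group $G$ does embed in the unitary
group of $\OO_2$.
\end{rem}

\subsection{}
In \cite[Section~3]{BKQ} it is asked whether the left action defining
$Y^\varphi$ descends to the reduced crossed product $B_r$ when the module
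is completed to the Hilbert $B_r$-module $Y_r$. For discrete groups the
answer is as follows. The same amenability condition is used for
self-similar groupoid actions by Miller and Steinberg \cite{MS}.

\begin{prop}
Let a discrete group $K$ act on a topological graph $E$ with cocycle
$\varphi$. The left action of $C_0(E^0)\rtimes K$ on $Y_r$ factors
through $B_r=C_0(E^0)\rtimes_rK$ if and only if the group
\[
K_e=\{g\in K:ge=e,\ \varphi(g,e)=1\}
\]
is amenable for every $e\in E^1$.
\end{prop}

\begin{proof}
For $v\in E^0$, the GNS representation of the state $b\mapsto b(v,1)$ is
the regular representation of $B_r$ at $v$. These representations are
jointly faithful, so the localizations of $Y_r$ at these states give a
faithful family of representations of $\LL(Y_r)$. By the formulas in
\cite[Section~3]{BKQ}, the localization at $v$ is
\[
\ell^2\bigl(\{(e,h)\in E^1\times K:s(e)=hv\}\bigr).
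\]
Here $a\in C_0(E^0)$ acts as multiplication by $a(r(e))$, and $g\in K$
acts by the permutation $(e,h)\mapsto(ge,\varphi(g,e)h)$. The stabilizer
of $(e,h)$ is $K_e$. We thus obtain direct sums of the representations
induced from evaluation at $r(e)$ and the trivial representation of
$K_e$, and every edge $e$ occurs. If $K_e$ is amenable, this induced
representation is weakly contained in the regular representation at
$r(e)$. Conversely, if it factors through $B_r$, then $\ell^2(K/K_e)$ is
weakly contained in $\ell^2(K)$, and so $K_e$ is amenable.
\end{proof}

For the automaton group $L$ we have $K_\#=G\times1$, so the reduced
correspondence does not exist in this case.

\subsection{}
Our argument uses infinitely many relations of $\Gamma$, and it says
nothing about maps that satisfy only finitely many of them approximately.
The following analogue for groups of the problem solved in \cite{OAI1}
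therefore remains open.

\begin{q}
Is there a countable group that does not embed in the unitary group of
the norm ultrapower of $\OO_2$? Is $\Gamma$ such a group?
\end{q}

\end{document}
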